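# Stable allocations with choice functions, and ℓ₁-nonexpansive fixed points, in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm for stable allocation in the integer Alkan–Gale model, in which choice functions are substitutable and size monotone and capacities are written in binary. Earlier algorithms were pseudo-polynomial or needed further assumptions. We also compute the two side-optimal stable allocations, decide existence in non-bipartite markets, and give an additive approximation scheme for linear optimization whose polynomial dependence on $1/\varepsilon$ is unavoidable. These results follow from a general theorem: an $\varepsilon$-fixed point of any $\ell_1$-nonexpansive self-map of $[0,1]^n$ can be found deterministically in time polynomial in $n$ and $\log(1/\varepsilon)$.

## 1. Introduction

Throughout, $\|\cdot\|$ is the $\ell_1$ norm. A map $f$ is *nonexpansive* if $\|f(x)-f(y)\|\le\|x-y\|$ for all $x,y$. The symbols $\le,\wedge,\vee$ act coordinatewise.

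### 1.1 The model

A *market* is a loopless multigraph $(V,E)$ with positive integer capacities $b_e\le B$, where $B\ge2$. Let $E_v$ be the set of edges at agent $v$, and let $x|_v$ be the restriction of $x$ to $E_v$.

Agent $v$ has a choice function $C_v$, given by an oracle. It maps each integer vector $0\le z\le b|_v$ to an integer vector $0\le C_v(z)\le z$. For $z'\le z$ it satisfies:

- **(S)** substitutability: $C_v(z)\wedge z'\le C_v(z')$;
- **(M)** size monotonicity: $\|C_v(z')\|\le\|C_v(z)\|$.

An integer vector $0\le x\le b$ is *acceptable* if $C_v(x|_v)=x|_v$ for all $v$. Agent $v$ *wants* $e\in E_v$ if $x_e<b_e$ and $C_v(x|_v+\mathbf 1_e)_e>x_e$. An acceptable $x$ is a *stable allocation* if no edge is wanted by both its ends.

If the graph is bipartite, with sides called firms and workers, this is the integer model of Alkan and Gale [1]. A stable $x^*$ is *firm-optimal* if $C_v(x^*|_v\vee x|_v)=x^*|_v$ for every firm $v$ and every stable $x$. Worker-optimality is symmetric. The bipartite case $b\equiv1$ is the CM-Model of Faenza and Zhang [2].

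### 1.2 Previous results

**Stable allocations.** Faenza and Zhang [2] asked for efficient algorithms in markets with choice functions. For $b\equiv1$ and quota-filling workers, they optimized linear functions over stable matchings through an affine representation of the lattice. En and Faenza [3] showed that optimization is NP-hard if (M) is weakened to consistency.

Karzanov [4] constructed the rotation poset for the whole integer Alkan–Gale model in time polynomial in $|E|$ and $B$. This settles the case of small capacities. His bound is polynomial in $\log B$ only under an additional "gapless" condition. For non-bipartite markets, Fleiner [5] solved the case $b\equiv1$, and Karzanov [6] gave a pseudo-polynomial algorithm in general.

With binary capacities, to our knowledge, no polynomial algorithm was known even for finding one stable allocation. The same question arose in the discrete-concave model of Eguchi, Fujishige and Tamura [7] from 2003. Iwata and Yokoi [8] answered it for the special case of polymatroid intersection.

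**Fixed points.** An $\varepsilon$-fixed point of an $\ell_p$-nonexpansive self-map of $[0,1]^n$ can be found with $\mathrm{poly}(n,\log(1/\varepsilon))$ *queries*. This is due to Chen, Li and Yannakakis [9] for $p=\infty$, and to Haslebacher, Lill, Schnider and Weber [10] for all $p$.

Polynomial *time* is known for $p=2$ [11] and for every fixed even $p$ [12]. For $p=\infty$ there is a quasi-polynomial algorithm [13] and, very recently, a polynomial one [14]. These do not transfer directly to $p=1$, since embedding $\ell_1^n$ isometrically in $\ell_\infty$ takes exponential dimension.

For $p=1$, Chen, Li and Yannakakis [15] obtained time $O(\log^{\lceil n/2\rceil}(1/\varepsilon))$ in fixed dimension. We know of no earlier polynomial or quasi-polynomial bound in general dimension. Haslebacher [16] reduced the ARRIVAL problem to the $\ell_1$ problem. Fan and Kim [17] then proved that ARRIVAL is in P by exploiting its explicit periodic structure.

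### 1.3 New results

All our algorithms are deterministic. Running time counts bit operations and oracle calls.

**Theorem 1.** *Let $f:[0,1]^n\to[0,1]^n$ be nonexpansive, given by an oracle that evaluates it at rational points to any requested number of bits. A point $x$ with $\|f(x)-x\|\le\varepsilon$ can be computed in time $\mathrm{poly}(n,\log(1/\varepsilon))$.*

**Theorem 2.** *Let $F$ be a nonexpansive self-map of an integer box $D\subseteq\{0,\dots,B\}^n$, given by an oracle, and let $D'\subseteq D$ be a sub-box. In time $\mathrm{poly}(n,\log B)$ one can find a fixed point of $F$ in $D'$ or decide that there is none.*

**Theorem 3.** *In time $\mathrm{poly}(|E|,\log B)$ one can find a stable allocation of any market or decide that there is none. In a bipartite market, the firm-optimal and worker-optimal stable allocations can be computed within the same bound.*

**Theorem 4.** *Consider bipartite markets with costs $c\in\mathbb Z^E$.*

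*(a) A stable allocation whose cost exceeds the minimum by at most $\varepsilon\sum_e|c_e|b_e$ can be computed in time polynomial in $|E|$, $\log B$, $1/\varepsilon$ and the encoding length of $c$.*

*(b) Every algorithm with this guarantee needs $\Omega(1/\varepsilon)$ oracle calls, and exact optimization needs $\Omega(B)$ calls. Both bounds hold with two quota-filling agents and three edges.*

Theorem 3 also gives a polynomial algorithm for the model of [7] (Corollary 12). We make no attempt to optimize the degrees of the polynomials, which are large.

### 1.4 Method

To prove Theorem 1 we repeatedly halve the residual $\|f(a)-a\|$ of a known point $a$. There are three ingredients.

1. **Transport.** We push a probability distribution from $a$ toward a prescribed target. The distribution stays within one cell of a coarse grid, and its *expected* residual stays as small as that of $a$, up to a negligible error. The residuals of its individual points may be exponentially larger.
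2. **Estimation.** The expected residual gives a valid constraint on the unknown solution, unless the solution shares a grid interval with the cell in some coordinate. We run multiplicative weights in each coordinate and use the quantiles of the weights as the grid. Both outcomes then make progress.
3. **Regularization.** Small separable perturbations at geometrically shrinking scales give the inverse-polynomial margin that multiplicative weights needs.

Several ideas have antecedents. We use the standard analysis of multiplicative weights [18]. The third ingredient adapts recursive regularization from convex optimization [19]. Distributions in place of fixed points are used in [12]. The exceptional role of a shared interval has a counterpart in the "missing period" lemma of [17]. The view of stable matchings as fixed points of nonexpansive or monotone maps goes back to Feder [20] and Fleiner [21]; Feder also solved the Boolean case of Theorem 2.

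## 2. Proof of Theorem 1

We may assume that $\varepsilon\le1$ is a power of two. Set
$$H=\lceil\log_2(8n/\varepsilon)\rceil,\qquad K=2048\,n^2H,\qquad \delta=1/K .$$
Let $q$ be the least integer such that $h=2^{-q}$ satisfies
$$2^{H+1}nh\le\delta\varepsilon, \tag{1}$$
and put $\Gamma=\{0,h,2h,\dots,1\}$. In this section "polynomial" means polynomial in $n$ and $\log(1/\varepsilon)$. The numbers $H,K,q$ are polynomial, and all queries will lie in $\Gamma^n$.

Fix a rational $\rho\in[\varepsilon,n]$ of polynomial length and a point $a\in\Gamma^n$ with $\|f(a)-a\|\le\rho$. Put $\xi=\delta\rho$. Our goal is a point of $\Gamma^n$ with residual at most $\rho/2$.

### 2.1 Two inequalities

A *regularizer* is a map $\psi(x)=(\psi_1(x_1),\dots,\psi_n(x_n))$ on the cube such that:

- each $\psi_i$ is nondecreasing and $2^H$-Lipschitz;
- $\|\psi(x)\|\le\rho/4$ for all $x$;
- $\psi$ can be evaluated on $\Gamma^n$ in polynomial time.

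Given a regularizer, define
$$g(x)=f(x)-x-\psi(x).$$
Then $g$ is $2^{H+1}$-Lipschitz, $\|g(x)\|\le2n$ everywhere, and $\|g(a)\|\le5\rho/4$.

Call $s\in\{-1,1\}^n$ a *sign vector* of $y-x$ if $s_i(y_i-x_i)\ge0$ for all $i$. The entry $s_i$ is arbitrary where $x_i=y_i$. Every such $s$ satisfies
$$s\cdot\big(g(x)-g(y)\big)\ \ge\ \|\psi(x)-\psi(y)\|. \tag{2}$$
Indeed, the left side equals
$$s\cdot(f(x)-f(y))+\|x-y\|+\|\psi(x)-\psi(y)\|,$$
and its first term is at least $-\|x-y\|$.

Suppose $y$ is obtained from $x$ by moving coordinate $i$ in direction $\tau\in\{-1,1\}$, and let $d=g(y)-g(x)$. In (2), take $s_i=\tau$ and choose $s_j$ with $s_jd_j=|d_j|$ for $j\ne i$. This gives
$$\tau d_i+\sum_{j\ne i}|d_j|\le0. \tag{3}$$
For fixed $i$ and $\tau$, the vectors $d$ satisfying (3) form a convex cone.

### 2.2 Transport

Suppose that for each $i$ we are given a strictly monotone list
$$a_i=t_{i,0},\ t_{i,1},\ \dots,\ t_{i,K_i}$$
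in $\Gamma$, with $0\le K_i\le K$. If $K_i>0$, let $\tau_i\in\{-1,1\}$ be its direction.

A *cell* is an index vector $k$ with $0\le k_i\le K_i$. Coordinate $i$ is *moving* if $k_i<K_i$. In that case $t_{i,k_i}$ is its *rear* value and $t_{i,k_i+1}$ is its *front* value. A *corner* of the cell is a point whose moving coordinates take rear or front values, and whose other coordinates equal $t_{i,K_i}$.

**Lemma 5.** *In polynomial time one can compute a cell, a distribution $\nu$ on its corners, and a rational vector $p$ such that*
$$\|p\|\le2\rho,\qquad \|p-\mathbb E_\nu g\|\le\xi,\qquad \tau_ip_i\le0\ \text{ for every moving } i .$$

**Proof.** Put
$$\theta=\frac1{2n},\qquad \Lambda=2n\left\lceil\log_2\frac{8n^2K}{\xi}\right\rceil,\qquad \zeta=\frac{\xi}{4(nK\Lambda+1)} .$$
Then $(1-\theta)^\Lambda\le\xi/(8n^2K)$. At each queried point $x$, fix a rational vector $\hat g(x)$ of polynomial length with $\|\hat g(x)-g(x)\|\le\zeta$.

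For moving $i$, let $\lambda_i(\nu)$ be the probability under $\nu$ that $x_i$ has the rear value. If $x_i$ has the rear value, let $x^{+i}$ be the corner obtained by changing it to the front value.

The algorithm maintains a cell, counters $\ell_i$, a number $M$, and a distribution $\nu$ on at most $2n+1$ corners. The invariant is
$$\|\mathbb E_\nu g\|\le M,\qquad \lambda_i(\nu)\le(1-\theta)^{\ell_i}\quad(i\text{ moving}). \tag{4}$$
Initially $k=0$, $\ell=0$, $M=5\rho/4$, and $\nu$ is the point mass at $a$.

*The linear systems.* Let $X$ consist of the support of $\nu$ and all corners $x^{+i}$ obtainable from a support point $x$. Consider distributions $\nu'$ on $X$ with
$$\|\mathbb E_{\nu'}\hat g\|\le M+\zeta,\qquad \lambda_j(\nu')\le(1-\theta)^{\ell_j}\quad(j\text{ moving}).$$
We form the following systems by adding constraints.

- System $P_0$ adds $\tau_j(\mathbb E_{\nu'}\hat g)_j\le\zeta$ for every moving $j$.
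- For each moving $i$, system $P_i$ adds $\lambda_i(\nu')\le(1-\theta)^{\ell_i+1}$.

Each is a linear feasibility problem of polynomial size.

*At least one system is feasible.* Choose a number $\sigma_i\in[0,\theta]$ for each moving $i$. Form $\nu_\sigma$ from $\nu$ by transferring mass $\sigma_i\nu(x)$ from $x$ to $x^{+i}$, for every moving $i$ and every $x$ whose $i$th coordinate has the rear value. Since $\sum_i\sigma_i\le1$, this is a distribution on $X$. It satisfies
$$\lambda_i(\nu_\sigma)=(1-\sigma_i)\lambda_i(\nu),\qquad z(\sigma):=\mathbb E_{\nu_\sigma}g=\mathbb E_\nu g+\sum_i\sigma_id^i,$$
where
$$d^i=\sum_{x:\ x_i\text{ rear}}\nu(x)\big(g(x^{+i})-g(x)\big).$$
The vector $d^i$ satisfies (3) with direction $\tau_i$.

Choose $\sigma$ to maximize $\sum_i\sigma_i$ subject to $\|z(\sigma)\|\le M$. The feasible set is compact and contains $0$. If some $\sigma_i=\theta$, then $\nu_\sigma$ solves $P_i$.

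Otherwise, suppose that $\tau_iz(\sigma)_i>0$ for some moving $i$. Increasing $\sigma_i$ by a sufficiently small $\eta>0$ changes $\|z(\sigma)\|$ by at most
$$\eta\Big(\tau_id^i_i+\sum_{j\ne i}|d^i_j|\Big)\le0 .$$
This contradicts maximality. So $\tau_iz(\sigma)_i\le0$ for all moving $i$, and $\nu_\sigma$ solves $P_0$.

*One step.* If $P_0$ is feasible, stop with a solution of it. Otherwise solve a feasible $P_i$. By Carathéodory's reduction, replace the solution by a distribution on at most $2n+1$ points with the same $\mathbb E\hat g$ and the same values $\lambda_j$. Call it $\nu$. Increase $\ell_i$ by one and $M$ by $2\zeta$. Then (4) holds.

If now $\ell_i=\Lambda$, *advance* coordinate $i$: move all remaining rear mass in that coordinate to the front, increase $k_i$ by one, and reset $\ell_i=0$. This leaves the other marginals unchanged and does not increase the size of the support. It changes $\mathbb E_\nu g$ by at most $4n(1-\theta)^\Lambda\le\xi/(2nK)$. Increase $M$ by $\xi/(2nK)$, which restores (4).

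*Termination.* There are at most $nK$ advances and at most $nK\Lambda$ steps before the last one. So at the end
$$M+\zeta\le5\rho/4+\xi\le2\rho.$$
Let $\nu$ be the final solution of $P_0$. Obtain $p$ from $\mathbb E_\nu\hat g$ by setting to zero each moving coordinate $j$ with $\tau_j(\mathbb E_\nu\hat g)_j>0$. Then $\|p\|\le2\rho$, the sign conditions hold, and $\|p-\mathbb E_\nu g\|\le(n+1)\zeta\le\xi$.

The linear systems use the support of the previous distribution but not its probabilities. Hence encoding lengths stay polynomially bounded throughout. ∎

### 2.3 Estimation

**Lemma 6.** *In polynomial time one can compute a distribution $\bar\nu$ on polynomially many points of $\Gamma^n$ such that every zero $y\in[0,1]^n$ of $g$ satisfies*
$$\mathbb E_{x\sim\bar\nu}\|\psi(x)-\psi(y)\|\le16n\delta\rho .$$

**Proof.** For each coordinate $i$, maintain positive weights $w_i$ on $\Gamma$, initially all equal to one. Let $\mu_i$ be the distribution proportional to $w_i$. Perform the following round $T=(q+1)/\delta^2$ times.

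*Choose the lists.* Compute the quantiles
$$\min\{t\in\Gamma:\mu_i([0,t])\ge j\delta\},\qquad j=1,\dots,K.$$
An open interval containing no quantile has mass at most $\delta$. Let $m_i$ be the quantile with $j=K/2$. Both $[0,m_i]$ and $[m_i,1]$ have mass at least $1/2$.

The $i$th list starts at $a_i$, passes in order through the distinct quantiles between $a_i$ and $m_i$, and ends at $m_i$. Apply Lemma 5 to obtain a cell, $\nu$ and $p$.

*Define the payoffs.* For moving $i$, let $\omega_i$ be the front value and let $J_i$ be the open interval between the rear and front values. For every other $i$, put $\omega_i=m_i$ and $J_i=\emptyset$, and redefine $\tau_i\in\{-1,1\}$ so that $\tau_ip_i\le0$. For all $i$ and $t\in\Gamma$ set
$$s_i(t)=\begin{cases}\tau_i&\text{if }\tau_i(t-\omega_i)\ge0,\\-\tau_i&\text{otherwise,}\end{cases}
\qquad u_i(t)=p_is_i(t)+3\rho\,\mathbf 1[t\in J_i].$$
Note that $|u_i(t)|\le5\rho$.

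*Update.* Multiply $w_i(t)$ by $1+\delta u_i(t)/(5\rho)$.

The output $\bar\nu$ is the average of the $T$ distributions $\nu$.

Each $w_i$ is constant on each of $O(T)$ intervals. Its values are products of at most $T$ rationals whose lengths have a common polynomial bound. So the weights can be stored, and their quantiles computed, in polynomial time.

We now prove two inequalities for each round.

First, $\omega_i$ lies between $a_i$ and $m_i$ if $i$ is moving, and equals $m_i$ otherwise. In both cases the set $\{t:s_i(t)=\tau_i\}$ contains all grid points of $[0,m_i]$ or all those of $[m_i,1]$. Thus $\tau_i\mathbb E_{\mu_i}s_i\ge0$. Since $\tau_ip_i\le0$ and $\mu_i(J_i)\le\delta$,
$$\mathbb E_{\mu_i}u_i\le3\delta\rho. \tag{5}$$

Second, let $g(y)=0$ and let $\hat y\in\Gamma^n$ be a nearest grid point. By (1), both $\|g(\hat y)\|$ and $\|\psi(\hat y)-\psi(y)\|$ are at most $\xi$. We claim that
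$$\sum_iu_i(\hat y_i)\ \ge\ \mathbb E_{x\sim\nu}\|\psi(x)-\psi(\hat y)\|-2\xi. \tag{6}$$

If $\hat y_i\in J_i$ for some $i$, the left side is at least $3\rho-\|p\|\ge\rho$. The expectation on the right is at most $\rho/2$, so (6) holds.

Otherwise, $s=(s_i(\hat y_i))_i$ is a sign vector of $\hat y-x$ for *every* corner $x$ of the cell. Averaging (2) over $\nu$ gives
$$s\cdot\mathbb E_\nu g\ \ge\ \mathbb E_\nu\|\psi(x)-\psi(\hat y)\|-\xi .$$
The left side of (6) is $s\cdot p\ge s\cdot\mathbb E_\nu g-\xi$, so (6) holds in this case too.

Let $u_i^r$ be the payoff in round $r$. By (5), the final total weight in coordinate $i$ is at most $|\Gamma|\exp(3\delta^2T/5)$. Since $\ln(1+v)\ge v-v^2$ for $|v|\le1/2$, the final weight of $\hat y_i$ is at least
$$\exp\Big(\frac{\delta}{5\rho}\sum_ru_i^r(\hat y_i)-\delta^2T\Big).$$
Also $\ln|\Gamma|\le q+1=\delta^2T$. Comparing the two bounds gives
$$\frac1T\sum_ru_i^r(\hat y_i)\le13\delta\rho.$$
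Sum over $i$, apply (6), and replace $\hat y$ by $y$. This yields
$$\mathbb E_{\bar\nu}\|\psi(x)-\psi(y)\|\le13n\delta\rho+3\xi\le16n\delta\rho. \qquad∎$$

### 2.4 Halving the residual

**Lemma 7.** *In polynomial time one can compute $a'\in\Gamma^n$ with $\|f(a')-a'\|\le\rho/2$.*

**Proof.** Put $\gamma=\rho/(4nH)$ and $r_k=8n2^{-k}$. By the choice of $\delta$, the bound in Lemma 6 equals $\gamma/32$.

We construct centers $c^0,\dots,c^H\in\Gamma^n$. Given the centers, define
$$\phi^k(x)_i=\max\Big\{-1,\min\Big\{1,\frac{x_i-c^k_i}{r_k}\Big\}\Big\},$$
$$\psi^k=\gamma\sum_{j<k}\phi^j,\qquad g^k(x)=f(x)-x-\psi^k(x).$$
For $k\le H$ the map $\psi^k$ is a regularizer. Its norm is at most $\gamma nH=\rho/4$, and its slopes lie between $0$ and $\gamma\sum_{j<H}1/r_j\le2^H$. All its summands are nondecreasing, so
$$\gamma\|\phi^k(x)-\phi^k(y)\|\le\|\psi^{k+1}(x)-\psi^{k+1}(y)\|. \tag{7}$$

We have $g^k(x)_i\ge0$ when $x_i=0$, and $g^k(x)_i\le0$ when $x_i=1$. By the Poincaré–Miranda theorem, $g^k$ has a zero $y^k$ in the cube. These zeros are used only in the analysis. We maintain
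$$\|c^k-y^k\|\le r_k/8. \tag{8}$$
For $k=0$ this holds with $c^0=a$, because $r_0/8=n$.

Assume (8) for some $k<H$. Then $\|\phi^k(y^k)\|\le1/8$. Also $g^{k+1}(y^k)=-\gamma\phi^k(y^k)$. Apply (2) to $g^{k+1}$ at the points $y^k,y^{k+1}$, and use (7):
$$\gamma\|\phi^k(y^k)-\phi^k(y^{k+1})\|\le\|g^{k+1}(y^k)\|\le\gamma/8 .$$
Hence $\|\phi^k(y^{k+1})\|\le1/4$. No coordinate of $\phi^k(y^{k+1})$ is truncated, and therefore
$$y^{k+1}=c^k+r_k\phi^k(y^{k+1}).$$

Apply Lemma 6 with $\psi=\psi^{k+1}$, and compute
$$\tilde c=c^k+r_k\,\mathbb E_{\bar\nu}\phi^k(x).$$
Each point $c^k+r_k\phi^k(x)$ lies coordinatewise between $c^k$ and $x$, so $\tilde c$ lies in the cube. By (7) and Lemma 6,
$$\|\tilde c-y^{k+1}\|\le r_k\,\mathbb E_{\bar\nu}\|\phi^k(x)-\phi^k(y^{k+1})\|\le r_k/32 .$$
Round $\tilde c$ to a point $c^{k+1}\in\Gamma^n$. By (1), the rounding error is at most $nh\le r_k/32$. So $\|c^{k+1}-y^{k+1}\|\le r_k/16=r_{k+1}/8$, which is (8) for $k+1$.

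Return $a'=c^H$. We have $f(y^H)-y^H=\psi^H(y^H)$ and $r_H\le\varepsilon\le\rho$. Therefore
$$\|f(a')-a'\|\le\|\psi^H(y^H)\|+2\|c^H-y^H\|\le\rho/4+r_H/4\le\rho/2. \qquad∎$$

**Proof of Theorem 1.** Start with $a=0$ and $\rho=n$. While $\rho>\varepsilon$, replace $a$ by the output of Lemma 7 and halve $\rho$. There are at most $H$ iterations. The grid $\Gamma$ is the same in all of them, so encoding lengths remain polynomial. ∎

## 3. Exact integer fixed points

For a box $X$, real or integer, let $\Pi_X$ be coordinatewise projection onto $X$. It is nonexpansive, and
$$\|z-y\|=\|z-\Pi_Xz\|+\|\Pi_Xz-y\|\qquad(y\in X). \tag{9}$$

**Lemma 8.** *Suppose a nonexpansive map $\Phi$ has a fixed point in a sub-box $X$ of its domain. Then every fixed point of $\Pi_X\circ\Phi$ is a fixed point of $\Phi$.*

**Proof.** Let $y=\Phi(y)\in X$ and $x=\Pi_X\Phi(x)$. By (9),
$$\|x-y\|\ge\|\Phi(x)-y\|=\|\Phi(x)-x\|+\|x-y\|. \qquad∎$$

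Let $F:D\to D$ be as in Theorem 2. Extend it to the convex hull $\bar D$ by
$$\bar F(x)=\int_0^1F(\lfloor x+t\mathbf 1\rfloor)\,dt .$$
This extension is nonexpansive, because $\int_0^1\big|\lfloor\alpha+t\rfloor-\lfloor\beta+t\rfloor\big|\,dt=|\alpha-\beta|$.

Suppose $x$ has $k$ nonintegral coordinates. Start from $v^0=\lfloor x\rfloor$ and raise these coordinates by one, in nonincreasing order of fractional part. This gives a path $v^0,\dots,v^k=\lceil x\rceil$. Its convex hull is a simplex that contains $x$, and $\bar F$ is affine on this simplex. In particular, $\bar F(x)$ can be evaluated with at most $n+1$ oracle calls.

**Lemma 9.** *An exact rational fixed point of $\bar F$ can be computed in time $\mathrm{poly}(n,\log B)$.*

**Proof.** Apply Theorem 1 with tolerance $\eta/B$ to the self-map $z\mapsto\bar F(\Pi_{\bar D}(Bz))/B$ of the unit cube. If $z$ is the output, then $x=\Pi_{\bar D}(Bz)$ satisfies $\|\bar F(x)-x\|\le\eta$.

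Minimize $\|\bar F(x')-x'\|$ over the simplex of $x$ described above. In barycentric coordinates this is a linear program with $O(n)$ variables and constraints, and with integer coefficients bounded by $B$. By Cramer's rule its optimum is either zero or at least $2^{-P}$, for a fixed polynomial $P=P(n,\log B)$. Taking $\eta=2^{-P-1}$ forces the optimum to be zero. ∎

Write $Q(x)=\prod_i\{\lfloor x_i\rfloor,\lceil x_i\rceil\}$.

**Lemma 10.** *If $\bar F(x)=x$, then $F$ maps $Q(x)$ into itself. If, in addition, $F$ has a fixed point, then it has one in $Q(x)$.*

**Proof.** Consider the integer walk $F(v^0),\dots,F(v^k)$. Its total length is at most $k$, and its convex hull contains $\bar F(x)=x$. None of the $k$ coordinates in which $x$ is nonintegral can be constant along the walk. So each of them changes exactly once, by one, and every other coordinate is constant. It follows that $F(v^0)$ and $F(v^k)$ are opposite corners of $Q(x)$.

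For $z\in Q(x)$,
$$\|F(z)-F(v^0)\|+\|F(z)-F(v^k)\|\le\|z-v^0\|+\|z-v^k\|=k .$$
This forces $F(z)\in Q(x)$.

Now let $F(y)=y$ and $z=\Pi_{Q(x)}y$. By (9),
$$\|y-z\|\ge\|y-F(z)\|=\|y-z\|+\|z-F(z)\|,$$
so $F(z)=z$. ∎

**Proof of Theorem 2.** It suffices to find a fixed point under the assumption that $D'$ contains one. We check the answer at the end, and report "none" if the check or any earlier step fails. By Lemma 8, we may replace $F$ by $\Pi_{D'}\circ F$ and $D$ by $D'$.

Compute a fixed point $x$ of $\bar F$ and let $Q=Q(x)$. By Lemma 10, $Q$ is invariant under $F$ and contains a fixed point of $F$. If $Q$ is a single point, we are done.

Otherwise split $Q$ into two opposite facets $Q_0,Q_1$. On $\bar Q$, projection onto $\bar Q_j$ sets one coordinate to a constant, so it is affine. Hence the extension of $\Pi_{Q_j}\circ F:Q_j\to Q_j$ is $\Pi_{\bar Q_j}\circ\bar F$. Use Lemma 9 to compute a fixed point $x^j$ of this extension, for $j=0,1$.

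One of the two facets contains a fixed point of $F$. So by Lemma 8, at least one $x^j$ is fixed by $\bar F$, and we can test this exactly. Replace $Q$ by $Q(x^j)$ for any such $j$. By Lemma 10, the new cube is again invariant and contains a fixed point of $F$. Its dimension is smaller, so at most $n$ repetitions are needed. ∎

## 4. Stable allocations

Axioms (S) and (M) imply *consistency*:
$$C_v(z)\le z'\le z\ \Longrightarrow\ C_v(z')=C_v(z). \tag{10}$$
Indeed, (S) gives $C_v(z)\le C_v(z')$, and (M) then forces equality.

Let $R_v(z)=z-C_v(z)$ be the rejected part of $z$. This map is monotone. To see this, let $z'\le z$. If $R_v(z')_e>0$, then (S) gives $C_v(z)_e\le C_v(z')_e$, so $R_v(z)_e\ge R_v(z')_e$. If $R_v(z')_e=0$, the same inequality is trivial.

For $z'\le z$, monotonicity and (M) give
$$\|R_v(z)-R_v(z')\|=\|z-z'\|-\big(\|C_v(z)\|-\|C_v(z')\|\big)\le\|z-z'\|.$$
For an arbitrary pair $z,z'$, pass through $z\wedge z'$. Thus $R_v$ is nonexpansive.

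Let $D$ be the integer box of tuples $y=(y^v)_{v\in V}$ with $0\le y^v\le b|_v$. It has $2|E|$ coordinates. For an edge $e$ with ends $v,w$, define
$$F(y)^v_e=b_e-R_w(y^w)_e .$$
Then $F:D\to D$ is nonexpansive. Comparing the two equations for each edge shows that $y$ is fixed exactly when there is $x\in\mathbb Z^E$ with
$$C_v(y^v)=x|_v\quad(v\in V),\qquad y^v_e+y^w_e=b_e+x_e\quad(e=vw\in E). \tag{11}$$

**Lemma 11.** *The vectors $x$ that occur in (11) are exactly the stable allocations.*

**Proof.** Assume (11). By (10), $x$ is acceptable. If $x_e<b_e$, then $y^v_e+y^w_e>2x_e$, so some end of $e$, say $v$, has $y^v_e\ge x_e+1$. By (10), $C_v(x|_v+\mathbf 1_e)=x|_v$. So $v$ does not want $e$, and $x$ is stable.

Conversely, let $x$ be stable. For each edge $e=vw$ choose an end $v$ that does not want it, and set $y^v_e=b_e$ and $y^w_e=x_e$. The second equation of (11) holds.

Whenever $y^v_e>x_e$, agent $v$ does not want $e$. Applying (S) to $x|_v+\mathbf 1_e\le y^v$ then gives $C_v(y^v)_e\le x_e$. Hence $C_v(y^v)\le x|_v$. Axiom (M), applied to $x|_v\le y^v$, gives equality. ∎

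**Proof of Theorem 3.** The first statement follows from Theorem 2 and Lemma 11.

Now let the market be bipartite. For an edge $e$ joining firm $v$ to worker $w$, use the coordinates $\alpha_e=y^v_e$ and $\beta_e=b_e-y^w_e$. In these coordinates $F$ becomes the map $G(\alpha,\beta)=(\alpha',\beta')$ given by
$$\alpha'_e=b_e-R_w\big((b-\beta)|_w\big)_e,\qquad \beta'_e=R_v(\alpha|_v)_e .$$
It is monotone and nonexpansive. The stable allocation associated with a fixed point is
$$x=\alpha-\beta. \tag{12}$$

The set $L$ of fixed points of $G$ is nonempty by Tarski's theorem. It is closed under $\vee$. Indeed, if $y,y'\in L$ and $z=y\vee y'$, then $G(z)\ge z\ge y$ and $\|G(z)-y\|\le\|z-y\|$, so $G(z)=z$. Symmetrically, $L$ is closed under $\wedge$.

If a sub-box meets $L$, the intersection therefore has a least and a greatest element. Each of their coordinates can be found by binary search using Theorem 2.

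Compute the greatest element $(\alpha^*,\beta^*)$ of $L$, and let $x^*$ be its allocation. Any stable $x$ comes from some $(\alpha,\beta)\in L$, and $x\le\alpha\le\alpha^*$. So for each firm $v$,
$$C_v(\alpha^*|_v)=x^*|_v\le x^*|_v\vee x|_v\le\alpha^*|_v .$$
By (10), $x^*$ is firm-optimal. Exchanging the two sides gives the worker-optimal allocation. ∎

In the model of [7], one is given two M♮-concave functions $U_1,U_2$ whose effective domains are down-closed subsets of $\{x\in\mathbb Z^E:0\le x\le b\}$ containing $0$. A vector $x$ is a *stable solution* if there are $z^1,z^2$ with $z^1\vee z^2=b$ such that $x$ maximizes $U_j$ over $\{x'\le z^j\}$ for $j=1,2$.

**Corollary 12.** *For integer-valued $U_1,U_2$ given by value oracles, a stable solution can be computed in time polynomial in $|E|$, $\log B$ and the encoding length of the values.*

**Proof.** Number the edges from $1$ and add $\sum_k(B+1)^{-k}x_k$ to both functions. This preserves M♮-concavity and makes all finite values distinct. The added term lies in $[0,1)$, so every new maximizer is also an original maximizer.

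Let $C_j(z)$ be the unique maximizer of the perturbed $U_j$ below $z$. Murota and Yokoi [22] proved that a choice function induced in this way by an M♮-concave function with unique maximizers satisfies (S) and (M). It can be evaluated in polynomial time by M♮-concave maximization [23, Chapter 10].

Apply Theorem 3 to the market with two agents joined by the parallel edges $E$. The second half of the proof of Lemma 11 supplies $z^1,z^2$. ∎

## 5. Linear optimization

The rotation poset can have $\Omega(B)$ elements even on a fixed graph [4], so it cannot be written down in polynomial time. Theorem 2 lets us construct a coarse version directly. We then use the minimum-cut method of [2, 24].

**Proof of Theorem 4(a).** By (12), the cost is the linear function $\hat c\cdot y$ of $y=(\alpha,\beta)\in L$, where $\hat c=(c,-c)$. Let $B_j$ be the capacity of the edge belonging to coordinate $j$, and put $\Delta_j=\lfloor\varepsilon B_j/2\rfloor+1$.

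Rounding $y_j$ down to a multiple of $\Delta_j$ decreases it by an amount in $[0,\varepsilon B_j/2]$. So a minimizer over $L$ of the rounded cost
$$\sum_j\hat c_j\Delta_j\lfloor y_j/\Delta_j\rfloor$$
has true cost within $\sum_j|\hat c_j|\varepsilon B_j/2=\varepsilon\sum_e|c_e|b_e$ of the optimum. We minimize the rounded cost exactly.

Compute the least and greatest elements $y^{\min},y^{\max}$ of $L$. Let
$$P=\{(j,t):t\text{ is a positive multiple of }\Delta_j,\ t\le y^{\max}_j\}.$$
Then $|P|\le4|E|/\varepsilon$. For $y\in L$, put $S(y)=\{(j,t)\in P:y_j\ge t\}$. Give the element $(j,t)$ weight $\hat c_j\Delta_j$. The rounded cost of $y$ is then the weight of $S(y)$.

For each $\pi=(j,t)\in P$, compute the least $y^\pi\in L$ with $y^\pi_j\ge t$, as in the proof of Theorem 3. A set $S\subseteq P$ equals $S(y)$ for some $y\in L$ if and only if
$$S(y^{\min})\subseteq S\qquad\text{and}\qquad S(y^\pi)\subseteq S\ \text{ for all }\pi\in S. \tag{13}$$
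Necessity follows from the minimality of $y^{\min}$ and $y^\pi$. For sufficiency, take $y=y^{\min}\vee\bigvee_{\pi\in S}y^\pi$. This point lies in $L$, and $S(y)=S(y^{\min})\cup\bigcup_{\pi\in S}S(y^\pi)=S$.

Finding a minimum-weight set satisfying (13) is a closure problem, which is solved by one minimum cut [25]. The formula for $y$, together with (12), recovers the allocation. ∎

When $\varepsilon<2/B$, every $\Delta_j$ equals one and the algorithm is exact. This recovers the pseudo-polynomial optimization result of [4].

**Proof of Theorem 4(b).** Join one firm and one worker by edges $0,1,2$ with capacities $2N,N,N$. Regard a vector $z$ as the set of *units* $(e,k)$ with $1\le k\le z_e$.

Each agent has a linear order on all units, in which the units of each edge appear in increasing order of $k$. From $z$, the agent chooses the first $\min\{2N,\|z\|\}$ available units. These choice functions are quota-filling and satisfy (S) and (M).

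The worker ranks all units of edges $1$ and $2$ before those of edge $0$. In market $\mathcal M_0$, the firm ranks the units of edge $0$ first, followed by
$$(1,1),(2,1),(1,2),(2,2),\dots,(1,N),(2,N).$$
For $1\le j\le N$, market $\mathcal M_j$ is obtained by swapping $(1,j)$ and $(2,j)$ in the firm's order.

We determine the stable allocations. A vector $x$ is acceptable exactly when $\|x\|\le2N$. If $\|x\|<2N$, both agents want edge $0$. If $\|x\|=2N$, the worker does not want edge $0$, but wants each unsaturated edge among $1,2$. The firm wants such an edge exactly when its next unit precedes a unit already held.

Hence $x$ is stable if and only if $\|x\|=2N$ and its units on edges $1,2$ form an initial segment of the firm's order on those two edges.

Take the cost $x_1-x_2$. In $\mathcal M_j$ with $j\ge1$, the minimum is $-1$, attained only at
$$x=(2N-2j+1,\ j-1,\ j).$$
For $\varepsilon=1/(4N)$ the permitted error is $1/2$, so the algorithm must return this allocation.

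A query distinguishes $\mathcal M_j$ from $\mathcal M_0$ only if the two swapped units occupy positions $2N$ and $2N+1$ among the units available to the firm. For any given query, this holds for at most one $j$.

Suppose an algorithm makes $k$ queries on $\mathcal M_0$. It gives the same output on at least $N-k$ of the markets $\mathcal M_1,\dots,\mathcal M_N$. That output is correct for at most one of them. Hence $k\ge N-1$. Since $B=2N$ and $\varepsilon=1/(4N)$, both lower bounds follow. ∎
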